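# A Carleman and log-convexity approach to the Bardos–Tartar conjecture in the plane and in free-slip domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Bardos–Tartar conjecture asserts that the states reached at a given time by the two-dimensional Navier–Stokes equations are dense in the energy space. It was recently proved for periodic flows with a steady force. We prove it in the whole plane, and in every bounded open set with the free-slip boundary condition, for any bounded time-dependent force. In both cases the values of solutions defined for all negative times are already dense. In bounded domains these solutions can be chosen with exponential growth, and we obtain a rate of approximation. We treat the question as the reconstruction of an initial state. Log-convexity controls the distant past, and a Carleman inequality controls a short window before the final time. The proof needs neither large spectral gaps nor regularity of the boundary. The no-slip condition is not covered.

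## 1. Introduction

Can a viscous fluid be brought close to any prescribed velocity field, at a prescribed time, by choosing only its initial state? For the linear Stokes system the answer is positive, by backward uniqueness. For nonlinear equations it may be negative: the solutions of $\partial_tu-\Delta u+u^3=0$ obey, at each positive time, a bound independent of their data. Bardos and Tartar [3] conjectured a positive answer for two-dimensional incompressible flows.

### 1.1. Starting point: the range of the Navier–Stokes flow

Let $\Omega$ be either $\mathbb R^2$ or a bounded open subset of $\mathbb R^2$. We consider

$$
\begin{cases}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=f,\quad \operatorname{div}u=0&\text{in }\Omega,\\
u\cdot n=0,\quad \operatorname{curl}u=0&\text{on }\partial\Omega .
\end{cases}\tag{1.1}
$$

The viscosity has been scaled to one. The boundary condition is the free-slip condition of Lions [12]. Section 2 gives it a meaning on arbitrary open sets.

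Let $\mathcal V$ be the space of divergence-free fields in $C_c^\infty(\Omega)^2$, and let $H$ be its closure in $L^2$. We assume throughout that $f\in L^\infty(\mathbb R;H)$. When $\Omega$ is smooth or is the plane, (1.1) defines continuous solution maps $\Phi(t,s):H\to H$ for $t\ge s$, see [12, 13]. The conjecture is that their ranges are dense in $H$.

### 1.2. Earlier results on backward behaviour

On the periodic square, Constantin, Foias, Kukavica and Majda [6] constructed many solutions that exist for all negative times and grow exponentially. They proved that the values of these solutions are dense for a norm weaker than that of $H$. Dascaliuc [7] studied their higher Sobolev norms, and Vukadinovic [14] treated filtered models. Guo and Titi [10] formulated a hyperviscous version of the conjecture.

Barnes, Liew and Titi [4] have recently proved the conjecture in the norm of $H$, together with its hyperviscous version, for periodic boundary conditions and a time-independent force. This is the closest result to ours. We rely on their abstract for its scope, and make no comparison of methods.

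To our knowledge, the conjecture was open in the plane and in general domains with a boundary. In the first case the spectrum is continuous. In the second, neither large spectral gaps nor a Fourier description of the nonlinearity is available.

Our strategy comes from a different inverse problem. To recover an initial polymer distribution, Doumic and Moireau [8] combine a Carleman inequality, effective on a time window, with a log-convexity estimate that reaches back to the initial time. They then characterise the reconstruction by a system with conditions at both ends of the time interval. We use the same division of tasks for a nonlinear equation, although none of their estimates is used directly. Log-convexity itself goes back to [1, 3]. The construction of solutions by prescribing high modes initially and low modes finally is taken from [6].

### 1.3. Plan of the article and main results

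Section 2 sets up the direct problem and its log-convexity inequality. In Section 3 we fix a target $v\in\mathcal V$ and a large parameter $\lambda$, and solve a two-ends problem. Section 4 contains the Carleman estimate (Theorem 4.1) and our two main results.

- **Bounded domains (Theorem 4.4).** For arbitrarily large $\lambda$, there is a solution on $(-\infty,0]$ such that
$$\|u(t)-v\|_{L^2}\le C\lambda^{-1/2}e^{\lambda|t|},\qquad t\le0 .$$
- **The plane (Theorem 4.6).** Every map $\Phi(t,s)$ has dense range, and the values at $t=0$ of finite-energy solutions on $(-\infty,0]$ are dense in $H$.

Two devices replace the spectral gaps. First, we compare $u$ with $\chi(t)v$, where the cut-off $\chi$ has *zero mean*. This cancels, to leading order, the only term that the Carleman inequality cannot absorb. Second, in the plane, the final condition *reflects* frequencies across the circle $|\xi|^2=\lambda$. The modes close to that circle then almost cancel on the support of $v$.

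### 1.4. Notation

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and scalar product, and $\|\cdot\|_p$ for the $L^p$ norm. We set $\langle x\rangle=(1+|x|^2)^{1/2}$ and
$$\nabla^\perp=(\partial_2,-\partial_1),\qquad \operatorname{curl}u=\partial_1u_2-\partial_2u_1,\qquad \{a,b\}=\nabla^\perp a\cdot\nabla b .$$

We work on a time interval $[-T,0]$. The constants in $\lesssim$, and the threshold in "$\lambda$ large", may depend on $\Omega$, $v$ and $\|f\|_{L^\infty(H)}$. When $\Omega=\mathbb R^2$ they may also depend on $T>0$. When $\Omega$ is bounded we take $T\ge1$, and they are independent of $T$.

## 2. The direct problem and its log-convexity

### 2.1. Functional setting

The operator $\nabla^\perp:H^1_0(\Omega)\subset L^2(\Omega)\to H$ is closed, and its adjoint is $\operatorname{curl}$. Hence
$$Au=\nabla^\perp\operatorname{curl}u,\qquad D(A)=\{u\in H:\operatorname{curl}u\in H_0^1(\Omega)\},$$
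is self-adjoint and nonnegative. Its nonzero spectrum is that of the Dirichlet Laplacian. In $\Omega$ we have $Au=-\Delta u$, so that $D(A)\subset H^2_{\rm loc}(\Omega)$ and $A\mathcal V\subset\mathcal V$. We put
$$A_\lambda=A-\lambda,\qquad Q(u)=\|A^{1/2}u\|^2-\lambda\|u\|^2 .$$

Each $a\in H$, extended by zero, equals $\nabla^\perp\psi_a$ for some $\psi_a\in H^1_{\rm loc}(\mathbb R^2)$. For $a\in\mathcal V$ we take $\psi_a$ with compact support. We use Wente's inequality [15, 5]:
$$\Big|\int_{\mathbb R^2}\{\alpha,\beta\}\gamma\Big|\le C\|\nabla\alpha\|\|\nabla\beta\|\|\nabla\gamma\|,\qquad\alpha,\beta,\gamma\in C_c^\infty(\mathbb R^2).\tag{2.1}$$
By density, it holds for all $\alpha,\beta$ with square-integrable gradients. It shows that the alternating trilinear form
$$J(a,b,c)=\int_{\mathbb R^2}\{\psi_a,\psi_b\}\psi_c$$
extends continuously from $\mathcal V^3$ to $H^3$. The integral formula remains valid if $c\in\mathcal V$, or if $a,b\in\mathcal V$.

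Following Arnold's analogy with the rigid body [2], we define $a\times b\in H$ by $(a\times b,c)=J(a,b,c)$, and set
$$B(u)=u\times Au=u\times A_\lambda u .$$

**Lemma 2.1.** *For $a,b\in H$, $e\in\mathcal V$ and $u\in D(A)$, we have*
$$\|a\times b\|\lesssim\|a\|\|b\|,\qquad \|a\times b\|\le\|\psi_a\|_\infty\|b\|,\tag{2.2}$$
$$|J(a,b,e)|\le C_e\|a\|_{L^2(\operatorname{supp}e)}\|b\|,\tag{2.3}$$
$$(B(u),e)=\int(u\cdot\nabla u)\cdot e=-\int u\otimes u:\nabla e .\tag{2.4}$$

*Proof.* The first bound is (2.1). The second follows from $J(a,b,e)=\int\{\psi_b,\psi_e\}\psi_a$ for $b,e\in\mathcal V$, and density.

For (2.3), let $a,b\in\mathcal V$ and write $J(a,b,e)=\int\{\psi_e,\psi_a\}(\psi_b-c)$, where $c$ is any constant. Apply Poincaré's inequality on a ball containing $\operatorname{supp}e$, and conclude by density.

Finally, $\omega=\operatorname{curl}u$ is a stream function of $Au$. Thus $(B(u),e)=\int\{\psi_u,\omega\}\psi_e=\int\omega\nabla\psi_u\cdot e$. Since $u\cdot\nabla u=\frac12\nabla|u|^2+\omega\nabla\psi_u$ in $\Omega$, we get (2.4). ∎

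Let $\mathcal W_T=L^2(-T,0;D(A))\cap H^1(-T,0;H)$. This space embeds in $C([-T,0];D(A^{1/2}))$. A *strong solution* of (1.1) on $[-T,0]$ is a function $u\in\mathcal W_T$ such that
$$u'+Au+B(u)=f.\tag{2.5}$$
A strong solution on $(-\infty,0]$ is one on every $[-T,0]$. In the plane or in a smooth domain, strong solutions are trajectories of $\Phi$.

### 2.2. A weighted form of log-convexity

**Proposition 2.2.** *Let $u\in\mathcal W_T$ satisfy $u'+Au+N=f$, with $(N,A_\lambda u)=0$ for almost every $t$. Then*
$$Q(u(0))+\int_{-T}^0e^{2\lambda t}\|A_\lambda u\|^2dt\le e^{-2\lambda T}Q(u(-T))+\int_{-T}^0e^{2\lambda t}\|f\|^2dt .\tag{2.6}$$

*Remark 1.* This applies to $N=B(u)$ for every $\lambda$. When $f=0$, it shows that the Dirichlet quotient $\|A^{1/2}u\|^2/\|u\|^2$ is nonincreasing, which is the convexity of $\log\|u(t)\|$.

*Proof.* We compute
$$\frac{d}{dt}Q(u)+2\lambda Q(u)=-2\|A_\lambda u\|^2+2(f,A_\lambda u)\le-\|A_\lambda u\|^2+\|f\|^2,$$
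multiply by $e^{2\lambda t}$ and integrate. ∎

## 3. Setting of the inverse problem

From now on $v\in\mathcal V$ is fixed and $\lambda\ge2$. Let $\Pi_-$ be the spectral projection of $A$ on $[0,\lambda)$, and let $\Pi_+=I-\Pi_-$. We look for a strong solution such that
$$\Pi_+u(-T)=0,\qquad u(0)-v\in W:=\{w\in H:\ \Pi_-w=-\kappa\,\mathcal M\Pi_+w\},\tag{3.1}$$
where $\kappa=1-\lambda^{-7/8}$ and $\mathcal M$ is defined next.

### 3.1. The final condition

*Bounded domains.* We take $\mathcal M=0$. By comparison with a square containing $\Omega$, there are $O(\Lambda)$ Dirichlet eigenvalues below $3\Lambda$. Hence there is $d\in(0,1]$ such that every interval $[\Lambda,2\Lambda]$, $\Lambda\ge2$, contains a point at distance at least $d$ from the spectrum of $A$. We only use such values of $\lambda$, and call them *admissible*. Then
$$d\|z\|\le\|A_\lambda z\|\quad(z\in D(A)),\qquad d\|w\|^2\le Q(w)\quad(w\in W\cap D(A^{1/2})).\tag{3.2}$$

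*The plane.* Every $\lambda\ge2$ is admissible. On the annulus $\Sigma=\{\lambda<|\xi|^2<\lambda+1\}$ we define the reflection
$$\xi^*=\sqrt{2\lambda-|\xi|^2}\;\frac{\xi}{|\xi|},$$
which preserves area. We set $\widehat{\mathcal Mw}(\xi^*)=\hat w(\xi)$ for $\xi\in\Sigma$, and $\widehat{\mathcal Mw}=0$ outside the reflected annulus. The operator $\mathcal M:\Pi_+H\to\Pi_-H$ is a contraction, and it does map real divergence-free fields to fields of the same kind. If $w\in W\cap D(A^{1/2})$ and $w_\Sigma$ is its part with frequencies in $\Sigma$, then
$$Q(w)=Q(\Pi_+w-w_\Sigma)+(1-\kappa^2)Q(w_\Sigma).\tag{3.3}$$

In both cases, $w\in W\cap D(A^{1/2})$ has spectrum in $[\lambda-1,\infty)$ and satisfies
$$\big\||A_\lambda|^{1/2}w\big\|^2\le2\lambda^{7/8}Q(w).\tag{3.4}$$
Since $|\mu-\lambda|\le\mu$ for $\mu\ge\lambda-1$, we have $|(A_\lambda v,w)|\le\|A^{1/2}v\|\,\||A_\lambda|^{1/2}w\|$. Therefore
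$$Q(\sigma v+w)\ge\tfrac12Q(w)-C\lambda,\qquad0\le\sigma\le1.\tag{3.5}$$

### 3.2. Solution of the two-ends problem

**Proposition 3.1.** *For every admissible $\lambda$, there is a strong solution on $[-T,0]$ satisfying (3.1). With $w_0=u(0)-v$, it obeys*
$$Q(w_0)+\int_{-T}^0e^{2\lambda t}\|A_\lambda u\|^2dt\lesssim\lambda,\qquad\|w_0\|\lesssim\lambda e^{3\lambda T}.\tag{3.6}$$

*Proof.* **First step: an approximate problem.** Consider the linear equation $z'+A_\lambda z=h$, with $h\in L^2(-T,0;H)$ and the conditions (3.1) imposed on $z$. We solve for $\Pi_+z$ forward in time, and then for $\Pi_-z$ backward. Both evolutions are contractions, and the second has a bounded generator. This gives a unique solution in $\mathcal W_T$, depending continuously on $h$, and
$$\sup_t\|z\|\lesssim\|v\|+\int_{-T}^0\|h\|\,dt.\tag{3.7}$$

Let $(e_i)\subset\mathcal V$ be an orthonormal basis of $H$, and let $E_n$ be the projection on its first $n$ vectors. Set
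$$B_n(u)=E_n(u\times E_nA_\lambda u)=\sum_{i,j\le n}(u,A_\lambda e_i)\,J(u,e_i,e_j)\,e_j .$$
Then $(B_n(u),A_\lambda u)=0$. The map $B_n:\mathcal W_T\to L^2(-T,0;H)$ is continuous and compact, because $H^1(-T,0)$ embeds compactly in $C([-T,0])$.

By Schaefer's fixed point theorem, the equation $u'+Au+B_n(u)=f$ has a solution satisfying (3.1), provided that we bound in $\mathcal W_T$ all solutions of the same problem with $(B_n,f,v)$ replaced by $(\sigma B_n,\sigma f,\sigma v)$, $\sigma\in[0,1]$.

**Second step: bounds independent of $n$ and $\sigma$.** Since $Q(u(-T))\le0$, inequalities (2.6) and (3.5) give the first bound of (3.6), with $w_0=u(0)-\sigma v$.

Let $z=e^{\lambda t}u$ and $0<\delta<1$. Split $z=z_1+z_2$, where $z_1$ is the part with spectrum in $[\lambda-\delta,\lambda+\delta]$. Then $\|z_2\|\le\delta^{-1}\|A_\lambda z\|$. If $\Omega$ is bounded and $\delta<d$, then $z_1=0$. In the plane, the Cauchy–Schwarz inequality in Fourier variables gives $\|\psi_{z_1}\|_\infty\lesssim(\delta/\lambda)^{1/2}\|z\|$. By (2.2), (3.7) and $\int\|A_\lambda z\|^2\lesssim\lambda$,
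$$\sup_t\|z\|\lesssim1+e^{\lambda T}\delta^{1/2}\sup_t\|z\|+e^{\lambda T}\lambda/\delta .$$
Taking $\delta=ce^{-2\lambda T}$ with $c$ small yields $\sup_t\|z\|\lesssim\lambda e^{3\lambda T}$. As $\|B_n(u)\|\lesssim\|u\|\|A_\lambda u\|$, the equation now bounds $u$ in $\mathcal W_T$.

**Third step: passage to the limit.** Along a subsequence, the solutions $u_n$ converge weakly in $\mathcal W_T$ to some $u$. By the Aubin–Lions lemma, they converge strongly in $L^2(-T,0;L^2_{\rm loc}(\Omega))$. Moreover $E_nA_\lambda u_n\rightharpoonup A_\lambda u$ in $L^2(-T,0;H)$.

By (2.3), $J(u_n,E_nA_\lambda u_n,e_j)$ tends to $(B(u),e_j)$ in the sense of distributions in time. Thus $u$ solves (2.5). The conditions (3.1) and the bounds (3.6) pass to weak limits, since $Q$ is nonnegative on $W$. ∎

In the plane, $Q(w_0)$ does not control $\|w_0\|$. The reflection provides a local substitute. With $\delta_0=e^{-8\lambda T}$, inequalities (3.4) and (3.6) give
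$$\mathcal E:=\int\big(\delta_0+\big||\xi|^2-\lambda\big|\big)|\hat w_0|^2d\xi\lesssim\lambda^{-1}+\lambda^{7/8}Q(w_0).\tag{3.8}$$

**Lemma 3.2.** *If $\Omega=\mathbb R^2$, then $\|\langle x\rangle^{-3}w_0\|^2\lesssim\lambda^{-1}+\lambda^{1/8}Q(w_0)$.*

*Proof.* By (3.3), the part of $w_0$ with frequencies $|\xi|^2\ge\lambda+1$ has squared norm at most $Q(w_0)$. The remaining part is, up to a constant factor,
$$\int_\Sigma\hat w_0(\xi)\big(e^{ix\cdot\xi}-\kappa e^{ix\cdot\xi^*}\big)d\xi .$$
The bracket has modulus at most $\lambda^{-7/8}+2|x|\lambda^{-1/2}(|\xi|^2-\lambda)$. By Cauchy–Schwarz,
$$\int_\Sigma|\hat w_0|\lesssim\big(\mathcal E\log(1+\delta_0^{-1})\big)^{1/2}\lesssim(\lambda\mathcal E)^{1/2},\qquad\int_\Sigma(|\xi|^2-\lambda)|\hat w_0|\lesssim\mathcal E^{1/2}.$$
This part is therefore bounded pointwise by $C\langle x\rangle\lambda^{-3/8}\mathcal E^{1/2}$. We conclude with (3.8) and $\langle x\rangle^{-2}\in L^2(\mathbb R^2)$. ∎

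## 4. Solution of the inverse problem

### 4.1. Carleman inequality on a short window

The following theorem improves the bound (3.6) on $Q(w_0)$ by a factor $\lambda^2$.

**Theorem 4.1.** *Let $\lambda$ be admissible and large, and let $u$ be given by Proposition 3.1. Then $Q(w_0)\lesssim\lambda^{-1}$. If $\Omega$ is bounded, then moreover*
$$\|u(t)-v\|\lesssim\lambda^{-1/2}e^{\lambda|t|},\qquad-T\le t\le0.\tag{4.1}$$

To prove it, we first localise in space, using two weights.

- If $\Omega$ is bounded, $\theta\in C_c^\infty(\Omega)$ equals $1$ on $\operatorname{supp}v$, and $\Theta=1$.
- If $\Omega=\mathbb R^2$, $\theta=\Theta=\langle x\rangle^{-3}$.

In both cases $|\partial^\alpha\theta|\lesssim\Theta$ for $|\alpha|\le2$, and $|\nabla\Theta|\lesssim\Theta\le1$. For $h\in H$ we define, with the resolvent taken on $\mathbb R^2$,
$$Kh=2(\lambda-\Delta)^{-1}\nabla^\perp(\theta\operatorname{curl}h).$$
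This operator acts like multiplication by $\theta$ at frequencies near $\sqrt\lambda$, and it eliminates the pressure.

**Lemma 4.2 (Local estimates).** *We have $\|Kh\|\lesssim\|\Theta h\|$ for $h\in H$. Let $z\in D(A)$, $G=A_\lambda z$ and $m=\|\Theta z\|+\lambda^{-1/2}\|G\|$. Then*
$$\|Kz-\theta z\|\lesssim\lambda^{-1/2}m,\tag{4.2}$$
$$\|z\times A_\lambda v\|\lesssim\lambda^{1/2}m,\tag{4.3}$$
$$\|K(z\times G)\|\lesssim\lambda^{-1/4}m\|G\|.\tag{4.4}$$

*Proof.* **First step: the operator $K$.** For $j=0,1,2$, the operator $(\lambda-\Delta)^{-1}\nabla^j$ has norm at most $\lambda^{j/2-1}$ on $L^2$. Since $\theta\operatorname{curl}h-\operatorname{curl}(\theta h)=O(\Theta|h|)$, the bound on $Kh$ follows.

Let $\omega=\operatorname{curl}z$. In $\Omega$ we have $-\Delta z=\nabla^\perp\omega=G+\lambda z$. Hence
$$(\lambda-\Delta)(\theta z)=2\nabla^\perp(\theta\omega)-\theta G-2\omega\nabla^\perp\theta-2\nabla\theta\cdot\nabla z-z\Delta\theta .$$
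The last three terms are sums of terms of the form $\partial(z\,\partial\theta)$ and $z\,\partial^2\theta$. Applying the resolvent gives (4.2).

**Second step: bounds on the vorticity.** The identity $\nabla^\perp\omega=G+\lambda z$ gives $\|\Theta\nabla\omega\|\le\lambda m$. Also,
$$\|\Theta\omega\|^2=\int z\cdot\nabla^\perp(\Theta^2\omega)\lesssim\|\Theta z\|\big(\|\Theta\nabla\omega\|+\|\Theta\omega\|\big).$$
Therefore
$$\|\Theta\omega\|\lesssim\lambda^{1/2}m,\qquad\|\Theta\nabla\omega\|\le\lambda m.\tag{4.5}$$

The fields $v_\lambda=\lambda^{-1}A_\lambda v$ are bounded in $C^1$ and supported in $\operatorname{supp}v$. We have $z\times A_\lambda v=Az\times v_\lambda-G\times v_\lambda$. By (2.2), the second term has norm $\lesssim\|G\|\le\lambda^{1/2}m$. For the first term and $e\in\mathcal V$,
$$|(Az\times v_\lambda,e)|=\Big|\int\{\psi_{v_\lambda},\psi_e\}\,\omega\Big|\lesssim\|\Theta\omega\|\|e\|.$$
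This proves (4.3).

**Third step: the quadratic term.** Let $g=\psi_G$ and $\varphi=\theta\omega\in H^1(\mathbb R^2)$. Since $z\times G=\lambda^{-1}Az\times G$,
$$\lambda\,\theta\operatorname{curl}(z\times G)=\theta\{\omega,g\}=\{\varphi,g\}-\omega\{\theta,g\}.\tag{4.6}$$
The operator $(\lambda-\Delta)^{-1}\nabla^\perp:H^{-1}(\mathbb R^2)\to L^2$ is bounded uniformly in $\lambda$. It thus suffices to bound (4.6) in $H^{-1}$ by $C\lambda^{3/4}m\|G\|$.

From $(\Delta+\lambda)\omega=-\operatorname{curl}G$ in $\Omega$ and (4.5), we get
$$(\Delta+\lambda)\varphi=-\operatorname{curl}(\theta G)+r,\qquad\|r\|\lesssim\lambda m .$$
Split $\varphi=\varphi_0+\varphi_1$ according to $|\xi|^2\le2\lambda$ or $|\xi|^2>2\lambda$. Then
$$\lambda^{1/2}\|\varphi_0\|+\|(\Delta+\lambda)\varphi_0\|\lesssim\lambda m,\qquad\|\nabla\varphi_1\|\lesssim\lambda^{1/2}m .$$
We now use the Euclidean form of Hörmander's spectral cluster bound [11]. Since
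$$\int_{\mathbb R^2}\frac{d\xi}{\lambda+(|\xi|^2-\lambda)^2}\le\pi^2\lambda^{-1/2},\tag{4.7}$$
the Cauchy–Schwarz inequality gives $\|\varphi_0\|_\infty\lesssim\lambda^{3/4}m$.

Let $\zeta\in C_c^\infty(\mathbb R^2)$. We integrate by parts for $\varphi_0$ and apply (2.1) to $\varphi_1$:
$$\Big|\int\{\varphi,g\}\zeta\Big|\lesssim\big(\|\varphi_0\|_\infty+\|\nabla\varphi_1\|\big)\|G\|\|\nabla\zeta\|\lesssim\lambda^{3/4}m\|G\|\|\nabla\zeta\|.$$
Finally, Ladyzhenskaya's inequality and (4.5) give $\|\omega\nabla\theta\|_4\lesssim\lambda^{3/4}m$. Hence $|\int\omega\{\theta,g\}\zeta|\lesssim\lambda^{3/4}m\|G\|\|\zeta\|_4$, and $H^1\subset L^4$ ends the proof. ∎

We now localise in time. Put $\ell=\log\lambda$ and $k_*=\lceil\log(\lambda\ell)\rceil$. For an integer $1\le k\le k_*$, define
$$
\chi_k(t)=\begin{cases}1,&\lambda|t|\le k,\\
(1-s)-(6k+3)s(1-s),&s=\lambda|t|-k\in[0,1],\\
0,&\lambda|t|\ge k+1.\end{cases}
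$$
With $\tau=(k+1)/\lambda$, this Lipschitz function satisfies
$$\int_{-\tau}^0\chi_k\,dt=0,\qquad|\chi_k|+\lambda^{-1}|\chi_k'|\lesssim k\lesssim\ell,\qquad\tau\lesssim\ell/\lambda.\tag{4.8}$$
For large $\lambda$ we have $\tau<T$. All constants below are independent of $k$. Set
$$U=\chi_kv,\quad z=e^{\lambda t}(u-U),\quad G=A_\lambda z,\quad R=e^{\lambda t}\big(f-U'-AU-B(U)\big).$$
Then $z(0)=w_0$ and
$$z'+G+u\times G+z\times A_\lambda U=R.\tag{4.9}$$
We introduce
$$D_k=\int_{-T}^0\|G\|^2dt,\qquad\rho_k=\int_{-T}^0\|R\|^2dt,\qquad X_k=\lambda^{-1}+Q(w_0)+D_k+\rho_k .$$

**Proposition 4.3 (Carleman inequality).** *Let $\lambda$ be admissible and large, let $1\le k\le k_*$, and assume that*
$$e^{2k}X_k\le\lambda\ell^3.\tag{4.10}$$
*Then $X_k\le2\lambda^{-1}+4\rho_k$. If $\Omega$ is bounded, we also have $\sup_{[-T,0]}\|z\|^2\lesssim X_k$.*

*Proof.* We drop the index $k$ from $\chi$, $D$, $\rho$ and $X$.

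**First step: the weighted identity.** Take the scalar product of (4.9) with $G$. The term $u\times G$ disappears, however large $u$ is, and $(z\times A_\lambda U,G)=-(B(z),A_\lambda U)$. Thus
$$\tfrac12\tfrac d{dt}Q(z)+\|G\|^2=(B(z),A_\lambda U)+(R,G).$$
Since $Q(z(-T))\le0$, integration gives
$$Q(w_0)+D\le\rho+2I,\qquad I=\lambda\int_{-\tau}^0\chi\,(B(z),v_\lambda)\,dt.\tag{4.11}$$
It suffices to prove that $|I|\le X/4$.

**Second step: local size of $z$.** Let $Z=Kz$, let $m(t)$ be as in Lemma 4.2, and put
$$M=X^{1/2}+\sup_{[-\tau,0]}\|Z\|<\infty.$$
We claim that
$$\int_{-\tau}^0m^2dt\lesssim\tau M^2,\qquad\|Z(0)\|^2\lesssim\lambda^{1/8}X.\tag{4.12}$$
The second bound follows from $\|Z(0)\|\lesssim\|\Theta w_0\|$, together with (3.2) or Lemma 3.2. Since $\lambda^{-1}D\le\tau X$, the first will follow from $m\lesssim M+\lambda^{-1/2}\|G\|$.

In the plane, $\theta=\Theta$, and (4.2) gives $m\le\|Z\|+C\lambda^{-1/2}m+\lambda^{-1/2}\|G\|$. The middle term is absorbed for large $\lambda$.

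If $\Omega$ is bounded, we take the scalar product of (4.9) with $z$:
$$\tfrac12\tfrac d{dt}\|z\|^2=(R-G,z)+(B(z),U).$$
By (3.2), (2.4) and (4.8), we get $\sup_{[-T,0]}\|z\|^2\lesssim X+\ell\tau\sup_{[-T,0]}\|z\|^2$. As $\ell\tau\to0$, this yields $\sup\|z\|^2\lesssim X$. This proves (4.12) and the last assertion of the proposition.

**Third step: $Z$ is almost constant on the window.** Apply $K$ to (4.9), and write $u=U+e^{-\lambda t}z$. Lemma 4.2, (2.2) and $\|G\|\le\lambda^{1/2}m$ give, on $[-\tau,0]$,
$$\|Z'\|\lesssim\|R\|+\ell\lambda^{1/2}m+e^k\lambda^{-1/4}m\|G\|.$$
We integrate, and use (4.12), then (4.10) and (4.8):
$$\int_{-\tau}^0\|Z'\|dt\lesssim\Big(\tau^{1/2}+\ell\lambda^{1/2}\tau+\lambda^{-1/4}\tau^{1/2}e^kX^{1/2}\Big)M\lesssim\ell^2\lambda^{-1/4}M.\tag{4.13}$$
For large $\lambda$ this implies $M\le2\big(X^{1/2}+\|Z(0)\|\big)$, so that
$$M^2\lesssim\lambda^{1/8}X.\tag{4.14}$$

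**Fourth step: use of the zero mean.** By (2.4), $(B(z),v_\lambda)=-\mathfrak q(\theta z)$, where
$$\mathfrak q(h)=\int_{\operatorname{supp}v}h\otimes h:\theta^{-2}\nabla v_\lambda$$
is a quadratic form bounded on $L^2$ uniformly in $\lambda$. Because $\int\chi=0$,
$$I=-\lambda\int_{-\tau}^0\chi(t)\big[\mathfrak q(\theta z(t))-\mathfrak q(Z(0))\big]dt .$$
By (4.2) and (4.13), $\|\theta z(t)-Z(0)\|\lesssim\ell^2\lambda^{-1/4}(M+m(t))$. Using (4.12) and (4.14), we obtain
$$|I|\lesssim\ell^3\lambda^{3/4}\int_{-\tau}^0(M+m)^2dt\lesssim\ell^4\lambda^{-1/4}M^2\lesssim\ell^4\lambda^{-1/8}X .$$
This is at most $X/4$ for large $\lambda$. ∎

*Proof of Theorem 4.1.* We enlarge the window one step at a time. Let $b_k=\lambda^{-1}+k^2\lambda e^{-2k}$. From (4.8) and the choice of $k_*$,
$$\rho_k\lesssim b_k,\qquad e^{2k}b_k\lesssim\lambda\ell^2\quad(k\le k_*),\qquad b_{k_*}\lesssim\lambda^{-1}.$$
By (3.6) and $\|A_\lambda v\|\lesssim\lambda$, we have $X_1\lesssim\lambda$. Hence (4.10) holds for $k=1$ when $\lambda$ is large.

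Suppose that (4.10) holds for some $k<k_*$. Proposition 4.3 gives $X_k\lesssim b_k$, with a constant that does not depend on the previous steps. The function $\chi_{k+1}-\chi_k$ is $O(k)$ and is supported where $k\le\lambda|t|\le k+2$. Therefore
$$D_{k+1}\le2D_k+Ck^2\lambda e^{-2k}.$$
It follows that $X_{k+1}\lesssim b_k$, and so $e^{2k+2}X_{k+1}\lesssim\lambda\ell^2$. This gives (4.10) for $k+1$, as soon as $\lambda$ exceeds a threshold independent of $k$.

At $k=k_*$ we obtain $Q(w_0)\le X_{k_*}\lesssim\lambda^{-1}$. If $\Omega$ is bounded, we also get $\|u(t)-\chi_{k_*}(t)v\|\lesssim\lambda^{-1/2}e^{\lambda|t|}$. The function $\chi_{k_*}-1$ is $O(\ell)$, and vanishes unless $e^{\lambda|t|}\ge\lambda\ell$. This proves (4.1). ∎

### 4.2. Density in bounded domains and Tikhonov regularisation

**Theorem 4.4.** *Let $\Omega\subset\mathbb R^2$ be any bounded open set, $f\in L^\infty(\mathbb R;H)$ and $v\in\mathcal V$. There is $C$ with the following property. For every large $\Lambda$, there exist $\lambda\in[\Lambda,2\Lambda]$ and a strong solution $u$ of (1.1) on $(-\infty,0]$ such that*
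$$\Pi_-u(0)=\Pi_-v,\qquad\|u(t)-v\|\le C\lambda^{-1/2}e^{\lambda|t|}\quad(t\le0).$$
*In particular, the values at $t=0$ of strong solutions on $(-\infty,0]$ with at most exponential growth are dense in $H$.*

*Proof.* Fix an admissible $\lambda\in[\Lambda,2\Lambda]$, and let $u_T$ be given by Proposition 3.1 for $T=1,2,\dots$. The bound (4.1) and the first bound of (3.6) are uniform in $T$. Together with (2.2) and (2.5), they bound $(u_T)_{T\ge T'}$ in $\mathcal W_{T'}$ for every $T'$.

We extract a diagonal subsequence and pass to the limit as in the third step of Proposition 3.1. The limit has the stated properties. The last assertion follows because $\mathcal V$ is dense in $H$. ∎

**Corollary 4.5.** *Let $\Omega$ be bounded and smooth, and let $T>0$. Then $\Phi(0,-T)H$ is dense in $H$. For $v\in\mathcal V$ and small $\alpha>0$,*
$$\inf_{u_0\in H}\Big(\|\Phi(0,-T)u_0-v\|^2+\alpha\|u_0\|^2\Big)\le\frac{C_T}{\log(1/\alpha)}.$$

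*Proof.* Take $u_0=u(-T)$ in Theorem 4.4, with $\Lambda=\log(1/\alpha)/(8T)$. The first term is $O(\Lambda^{-1})$, and the second is $O(\alpha e^{4\Lambda T})=O(\alpha^{1/2})$. ∎

*Remark 2.* The proof of Theorem 4.4 also applies to mean-zero flows on any flat torus. One takes $\theta=\Theta=1$ and obtains (2.1) by a partition of unity. The integral (4.7) becomes a lattice sum of the same order, since an annulus of radius $r$ and width $1$ contains $O(1+r)$ lattice points. Thus the exponentially growing solutions studied in [6] are dense for the energy norm. The density of the range for periodic flows with a steady force is due to [4].

### 4.3. Density in the plane

In the plane, we only have an exponentially large bound on the energy of $w_0$. However, $w_0$ has high frequency and interacts weakly with the flow, so that viscosity removes it in a time proportional to $T$.

**Theorem 4.6.** *Let $\Omega=\mathbb R^2$ and $f\in L^\infty(\mathbb R;H)$. Then $\Phi(t,s)H$ is dense in $H$ for all $s<t$. Moreover, the values at $t=0$ of strong solutions on $(-\infty,0]$ are dense in $H$.*

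*Proof.* **First step: linear decay of the error.** Fix $T>0$ and $v\in\mathcal V$. Let $u$ and $w_0$ be given by Proposition 3.1, and let $\lambda\to\infty$. Theorem 4.1 and (3.8) give $\mathcal E\lesssim\lambda^{-1/8}$.

For $t\ge0$, put $q(t)=e^{-tA}w_0$ and $a(t)=\int e^{-t|\xi|^2}|\hat w_0|\,d\xi$. Since $\hat w_0$ is supported in $\{|\xi|^2\ge\lambda-1\}$, we have $\|q\|_\infty+\|\psi_q\|_\infty\lesssim a$. By Cauchy–Schwarz,
$$\int_0^\infty a^2dt\lesssim\mathcal E\int_{\lambda-1}^\infty\frac{d\mu}{\mu(\delta_0+|\mu-\lambda|)}\lesssim\mathcal E\,\frac{\log(\lambda/\delta_0)}\lambda\lesssim\mathcal E .$$
Furthermore, by Plancherel's theorem,
$$\int_0^\infty\|A_\lambda q\|^2dt\lesssim\int\frac{(|\xi|^2-\lambda)^2}{|\xi|^2}|\hat w_0|^2d\xi\le\mathcal E .$$
By (2.2), $\|B(q)\|\le\|\psi_q\|_\infty\|A_\lambda q\|$. Setting $\beta=\|q\|_\infty^2+\|B(q)\|$ and using (3.6), we conclude that
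$$\int_0^\infty\beta\,dt\to0,\qquad\|q(4T)\|\lesssim\lambda e^{3\lambda T}e^{-4(\lambda-1)T}\to0.\tag{4.15}$$

**Second step: nonlinear decay of the error.** Continue $u$ to positive times. Let $\bar u(t)=\Phi(t,0)v$ and $y=u-\bar u-q$, so that $y(0)=0$. With $\mathfrak b(a_1,a_2,a_3)=\int(a_1\cdot\nabla a_2)\cdot a_3$, we have
$$\tfrac12\tfrac d{dt}\|y\|^2+\|\nabla y\|^2=-\mathfrak b(y,\bar u,y)+\mathfrak b(q,y,\bar u)+\mathfrak b(\bar u+y,y,q)-(B(q),y).$$
By Ladyzhenskaya's inequality, the right-hand side is at most
$$C\Big(\|\nabla\bar u\|\|y\|+\|q\|_\infty(\|\bar u\|+\|y\|)\Big)\|\nabla y\|+\|B(q)\|\|y\|.$$
Hence, on $[0,4T]$,
$$\tfrac d{dt}\|y\|^2\lesssim\big(\|\nabla\bar u\|^2+\beta\big)\|y\|^2+\beta .$$
Gronwall's lemma and (4.15) give $u(4T)\to\bar u(4T)$ in $H$. Since $\mathcal V$ is dense and $\Phi(4T,0)$ is continuous, we have proved
$$\Phi(4T,0)H\subset\overline{\Phi(4T,-T)H}.\tag{4.16}$$

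**Third step: the closure of the range does not depend on the duration.** Fix $t$, and let $\mathcal R_s=\overline{\Phi(t,t-s)H}$ for $s>0$. These sets decrease as $s$ grows. Applying (4.16) to a translate of $f$, with $T=s/4$, gives $\mathcal R_s\subset\mathcal R_{5s/4}$. Thus $\mathcal R_s$ is independent of $s$.

For $v\in\mathcal V$, every solution satisfies $\frac d{dt}\|u-v\|^2\lesssim1+\|u-v\|^2$. Hence $\Phi(t,t-s)v\to v$ as $s\to0$. The common closed set $\mathcal R_s$ therefore contains $\mathcal V$, and equals $H$.

**Fourth step: solutions for all negative times.** We use the abstract Mittag-Leffler argument, see [9]. Let $v_0\in H$ and $\varepsilon>0$. By the third step and continuity, we can choose $v_1,v_2,\dots$ successively so that
$$\|\Phi(-j,-n-1)v_{n+1}-\Phi(-j,-n)v_n\|\le2^{-n-1}\varepsilon,\qquad0\le j\le n .$$
The limits $u_j=\lim_n\Phi(-j,-n)v_n$ then exist. They satisfy $\Phi(-j,-j-1)u_{j+1}=u_j$ and $\|u_0-v_0\|\le\varepsilon$, and so define a solution on $(-\infty,0]$. This solution is strong, because two-dimensional finite-energy solutions are strong after their initial time [13]. ∎

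## 5. Conclusion

We have proved the Bardos–Tartar conjecture in the plane and in all bounded free-slip domains. Log-convexity removes the nonlinearity from the estimates in the distant past, where the solution may be exponentially large. The Carleman inequality is then needed only on a window of length about $\log\lambda/\lambda$. On that window the weighted error is almost constant near the target, and a cut-off of zero mean cancels its leading contribution.

Two questions remain open. In the plane, our argument gives no growth rate as $t\to-\infty$. Under the no-slip condition, the identity $(B(u),Au)=0$ fails because vorticity is produced at the wall, so that Proposition 2.2 no longer applies.

## References

1. S. Agmon, L. Nirenberg, Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space, *Comm. Pure Appl. Math.* 20 (1967).
2. V. Arnold, Sur la géométrie différentielle des groupes de Lie de dimension infinie et ses applications à l'hydrodynamique des fluides parfaits, *Ann. Inst. Fourier* 16 (1966).
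3. C. Bardos, L. Tartar, Sur l'unicité rétrograde des équations paraboliques et quelques questions voisines, *Arch. Rational Mech. Anal.* 50 (1973), 10–25.
4. D. Barnes, S. Liew, E. S. Titi, The Bardos–Tartar conjecture for the Navier–Stokes equations, arXiv:2610.21530 (2026).
5. H. Brezis, J.-M. Coron, Multiple solutions of H-systems and Rellich's conjecture, *Comm. Pure Appl. Math.* 37 (1984), Appendix.
6. P. Constantin, C. Foias, I. Kukavica, A. Majda, Dirichlet quotients and 2D periodic Navier–Stokes equations, *J. Math. Pures Appl.* 76 (1997), 125–153.
7. R. Dascaliuc, On backward-time behavior of the solutions to the 2-D space periodic Navier–Stokes equations, *Ann. Inst. H. Poincaré Anal. Non Linéaire* 22 (2005), 385–401.
8. M. Doumic, P. Moireau, Asymptotic approaches in inverse problems for depolymerization estimation, arXiv:2410.00460 (2024).
9. J. Esterle, Mittag-Leffler methods in the theory of Banach algebras and a new approach to Michael's problem, *Contemp. Math.* 32 (1984).
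10. Y. Guo, E. S. Titi, On the backward behavior of some dissipative evolution equations, arXiv:1502.07434 (2015).
11. L. Hörmander, The spectral function of an elliptic operator, *Acta Math.* 121 (1968).
12. J.-L. Lions, *Quelques méthodes de résolution des problèmes aux limites non linéaires*, Dunod, 1969.
13. R. Temam, *Navier–Stokes Equations: Theory and Numerical Analysis*, North-Holland, 1977.
14. J. Vukadinovic, Density of global trajectories for filtered Navier–Stokes equations, *Nonlinearity* 17 (2004), 953–974.
15. H. C. Wente, An existence theorem for surfaces of constant mean curvature, *J. Math. Anal. Appl.* 26 (1969), 318–344.
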